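\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\les}{\lesssim}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\ddtau}{\frac{\mathrm{d}}{\mathrm{d}\tau}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Generic breakdown for the Muskat equation]{Generic breakdown of large solutions of the Muskat equation in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

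\begin{abstract}
We prove that finite time breakdown is the rule for large solutions of the stable Muskat equation. For an open and dense set of profiles $g$, in 2D and in 3D, the solution issued from $Lg$ has a finite lifespan for every large enough amplitude $L$. It cannot be continued as a graph, even in a weak sense. The criteria on $g$ are explicit. In 2D, every Morse profile with at least three critical points and distinct nonzero critical values breaks down within a time $O(L^{-1/2})$. In 3D, it is enough that $g$ has a saddle point and, at the same height, a separate hill.
\end{abstract}

\maketitle

\section{Introduction}

The Muskat problem describes two incompressible fluids which move through a porous medium according to Darcy's law. We consider fluids of equal viscosities, with the heavier one below the graph $y=f(t,x)$, $x\in\R^d$. The physical cases are $d=1$ (2D) and $d=2$ (3D). When the density jump is equal to one, the contour equation of C\'ordoba and Gancedo~\cite{CG} takes the form
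\begin{equation}\label{Muskat}
\partial_t f(t,x)=\frac{1}{2^d\pi}\int_{\R^d}
\frac{\alpha\cdot\big(\nabla f(t,x)-\nabla f(t,x-\alpha)\big)}
{\big(|\alpha|^2+(f(t,x)-f(t,x-\alpha))^2\big)^{\frac{d+1}{2}}}\dd\alpha .
\end{equation}

Our starting point is the work of Alazard and Nguyen~\cite{AN}. They solved the 3D equation locally in time for all data in the critical space $\dot H^2\cap W^{1,\infty}$, and globally in time for small data (a result first obtained by Gancedo and Lazar~\cite{GL}). As they point out, the lifespan cannot be bounded from below in terms of the critical norm, because of the breakdown examples of~\cite{CCFGL,CCFG}. Those examples are very special. This leaves open whether a typical large solution is global. The goal of this paper is to show that it is not.

\subsection{The equation and its scaling invariance}
Equation~\eqref{Muskat} expresses that the density $\rho=\one_{\{y<f(t,x)\}}$ solves the incompressible porous media system
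\begin{equation}\label{IPM}
\partial_t\rho+\dv(\rho u)=0,\qquad u=-\nabla p-\rho e,\qquad \dv u=0,
\end{equation}
where $e$ is the upward unit vector. This system makes sense for any bounded measurable $f$. We call $f$ a \emph{graph solution} if it is bounded in $L^2\cap L^\infty$ and $\rho$ solves~\eqref{IPM} weakly (see Definition~\ref{D:graph}). We set
$$
T^*(f_0)=\sup\{T\ge 0 : \text{there is a graph solution on $[0,T]$ with initial data } f_0\}.
$$
No smoothness, continuity or uniqueness is required. An upper bound for $T^*$ is therefore an upper bound for the lifespan of the strong solutions.

The equation is invariant under $f\mapsto\lambda^{-1}f(\lambda t,\lambda x)$, and the norms of $\dot W^{1,\infty}$ and $\dot H^{1+d/2}$ are critical. We study the data $Lg$, where the profile $g$ is fixed and $L\to+\infty$. By scaling, this is the same as studying the data $g(Lx)$.

\subsection{Cauchy problem}
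The known results fall into three groups (see also the survey~\cite{GrL}).

\begin{enumerate}[(i)]
\item \textbf{Local existence.} It holds in the subcritical Sobolev spaces \cite{CG,Mat,AL,NP,MP}, and at critical regularity in $H^{3/2}(\R)$ \cite{AN2}, in $\dot H^2\cap W^{1,\infty}(\R^2)$ \cite{AN} and for $C^1$ data \cite{CNX}.

\item \textbf{Global existence.} It is known for slopes of moderate size \cite{CCGS,Cam,Cam3}, for data which are small in a critical Sobolev norm \cite{CL,GL,AN}, and for monotone data in 2D \cite{DLL,Cam}.

\item \textbf{Breakdown.} Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} proved that a nonempty open set of smooth 2D graphs overturn. Loss of smoothness after overturning was obtained in \cite{CCFG}, and further turning scenarios in \cite{GG,CGZ1,CGZ2}. These proofs start from a carefully designed analytic curve which already has a vertical tangent, and solve the equation forward and backward in time. They do not decide the fate of a given graph. On the half-plane, Zlato\v{s} \cite{Z} obtained singularities by a different mechanism, which relies on contact with the bottom.
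\end{enumerate}

Our main result shows that, along a generic ray, all large data break down.

\begin{theorem}\label{main}
Let $d=2$ and $s>1$, or $d=1$ and $s>5/2$. There is an open and dense set $\mathcal G\subset H^s(\R^d)$ such that, for each $g\in\mathcal G$, there exists $L_0$ with
$$
T^*(Lg)<+\infty\qquad\text{for all } L\ge L_0 .
$$
\end{theorem}

For $d=2$ this includes the critical space $H^2(\R^2)$. If $g\in\mathcal G$ is Lipschitz, the solution given by~\cite{AN} with data $Lg$ is thus global for all small $L$ and for no large $L$. Moreover, the data which produce a global solution contain no nonempty open cone.

Theorem~\ref{main} follows from two criteria which can be read off the level sets of $g$. In 3D the condition is the following.

\begin{enumerate}
\item[(S)] For some $c>0$, the level set $\{g=c\}$ contains exactly one critical point, which is a nondegenerate saddle. If $K_1$ is the connected component of $K=\{g\ge c\}$ containing this saddle, then another component $K_2$ of $K$ lies in the unbounded component of $\R^2\setminus K_1$.
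\end{enumerate}

A typical example consists of two hills joined by a pass, and a third hill which is still separated from them at the height of the pass.

\begin{theorem}\label{T:3D}
Let $g\in C^3(\R^2)\cap L^2(\R^2)$ tend to $0$ at infinity, and assume that $g$ or $-g$ satisfies {\rm(S)}. For every $M>0$ there exists $\eps_0>0$ such that, if
$$
0<\eps\le\eps_0,\qquad L\ge\eps^{-5/2},\qquad \|f_0-Lg\|_{L^\infty}\le\eps^2L,\qquad \|f_0\|_{L^2}\le ML,
$$
then $T^*(f_0)\le\eps L$. In particular, $T^*(Lg)\le L^{3/5}$ for all large $L$.
\end{theorem}

The perturbation $f_0-Lg$ may be arbitrarily rough, and its amplitude may be a fixed fraction of that of $Lg$. In 2D the condition is simpler, and the lifespan tends to zero.

\begin{enumerate}
\item[(C)] For some $c\neq0$, the level set $\{g=c\}$ contains exactly one critical point $x_1$, which is nondegenerate, and at least one other point.
\end{enumerate}

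\begin{theorem}\label{T:2D}
Let $g\in C^2(\R)\cap L^2(\R)$ tend to $0$ at infinity and satisfy {\rm(C)}. Let $x_2\ne x_1$ be the smallest or the largest point of $\{g=c\}$. Then, for some absolute constant $C_*$,
$$
\limsup_{L\to+\infty}L^{1/2}\,T^*(Lg)\le C_*\,\frac{|g''(x_1)|^{1/2}\,|x_2-x_1|^{3/2}}{|g'(x_2)|}\cdot
$$
Condition {\rm(C)} holds whenever $g$ is a Morse function with at least three critical points and with distinct nonzero critical values.
\end{theorem}

Let us say what is not proved here. We do not identify the first singularity of a smooth solution. The proof points to overturning, but it does not exclude an earlier loss of regularity with bounded slope. Whether a bound on the slope guarantees regularity is the question raised in~\cite{CGSV}, and we do not settle it. We also give no matching lower bounds for $T^*$, and we say nothing about a profile made of a single hill. Such a profile is approximated in Theorem~\ref{main} by adding small hills far away.

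\subsection{Strategy of the proof and plan of the paper}
For large $L$, the heavy fluid forms tall columns with nearly vertical walls, which sink with unit speed. At each height, a sinking column acts as a horizontal sink, whose strength is the derivative of the area of its cross-section. This strength is singular at a critical level of $g$. A neighbouring column is therefore pulled sideways much more at that level than just above or below it, and its walls cannot remain graphs. The role of a shear acting on a vertical wall goes back to~\cite{CCFGL}. The new point is that the critical points of a large profile always create one.

We do not follow the solution, for which no suitable estimates are available. We argue by contradiction, in the spirit of virial arguments, and use only the positivity of the measure $\mu=-\partial_y\rho$. Section~\ref{S:2} defines graph solutions and controls the pressure created by the low part of the interface. In Section~\ref{S:3} we write the nonlinearity as the integral against $\mu$ of a function which depends on $\rho$ only through $\rho\in L^\infty$. As a result, the errors are bounded by the mass of $\mu$ and not by derivatives of $f$. Section~\ref{S:4} proves Theorem~\ref{T:3D}, and Section~\ref{S:5} proves Theorems~\ref{T:2D} and~\ref{main}.

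\subsection{Notations}
\begin{enumerate}
\item Points of $\R^{d+1}$ are written $X=(x,y)$, and $\langle X\rangle=(1+|X|^2)^{1/2}$.
\item $|E|$ is the Lebesgue measure of $E$, and $\one_E$ is its indicator function.
\item $A\les B$ means $A\le CB$, where $C$ depends only on fixed quantities, and never on $L$, $\eps$, the time or the solution.
\item Relations involving a time derivative hold for almost every time, and the differentiated functions are Lipschitz.
\end{enumerate}

\section{Preliminaries}\label{S:2}

\subsection{The Newtonian kernel}
Let $G$ be the fundamental solution of the Laplacian in $\R^{d+1}$, and let $P_a$ be the Poisson kernel of $\R^d$, whose integral is $1$. Then
\begin{equation}\label{kernel}
\nabla G(X)=\frac{X}{2^d\pi|X|^{d+1}},\qquad \partial_yG(x,y)=\frac12\sgn(y)P_{|y|}(x).
\end{equation}
By rearrangement, if $B\subset\R^n$ is measurable, then
\begin{equation}\label{rearr}
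\sup_{\xi'\in\R^n}\int_B|\xi-\xi'|^{1-n}\dd\xi\les |B|^{1/n}.
\end{equation}

\subsection{Graph solutions}
Given a bounded measurable function $f$ on $\R^d$, set $\rho=\one_{\{y<f(x)\}}$ and
\begin{align}
\nabla q(X)&=\int_{\R^d}\Big(\nabla G(x-x',y-f(x'))-\nabla G(x-x',y)\Big)\dd x',\label{defq}\\
u&=-(\rho-\one_{\{y<0\}})e-\nabla q.\label{defu}
\end{align}
The integrand in~\eqref{defq} is $O(|x'|^{-d-1})$ at infinity, so the integral converges for almost every $X$ and is locally integrable. Since $\Delta q=-\partial_y(\rho-\one_{\{y<0\}})$, the field $u$ is divergence free. It is the Darcy velocity in~\eqref{IPM}, with $p=q+\max(-y,0)$.

\begin{definition}\label{D:graph}
A graph solution on $[0,T]$ with initial data $f_0$ is a measurable function $f$ such that $f(0)=f_0$, $\sup_{t\le T}\big(\|f(t)\|_{L^2}+\|f(t)\|_{L^\infty}\big)<+\infty$, and
\begin{equation}\label{weak}
\int\rho\,\Phi\dd X\Big|_{0}^{t}=\int_0^t\!\!\int\rho\,(\partial_t\Phi+u\cdot\nabla\Phi)\dd X\dd t'
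\end{equation}
for all $t\in[0,T]$ and all $\Phi\in C_c^\infty(\R\times\R^{d+1})$.
\end{definition}

The strong solutions of~\eqref{Muskat} which are bounded in $L^2\cap L^\infty$ are graph solutions. Indeed, by the jump relations for the single layer potential, the normal trace $u\cdot(-\nabla f,1)$ on the interface is the right-hand side of~\eqref{Muskat}. This is how that equation is derived in~\cite{CG}; see also~\cite{Mat,MP}.

The class of graph solutions is invariant under $x\mapsto-x$. It is also invariant under $f\mapsto-f$, which replaces $\rho(x,y)$ by $1-\rho(x,-y)$ and reflects $u$.

\subsection{Splitting of the pressure}

\begin{lemma}\label{L:split}
Let $f\in L^2\cap L^\infty$, $k>0$, $E=\{f>k\}$ and $\Lambda=\|f\|_{L^2}/k$. Then $|E|\le\Lambda^2$, and in the half-space $y\ge2k$ we have
\begin{equation}\label{split}
\nabla q(X)=\int_E\nabla G(x-x',y-f(x'))\dd x'+r(X),
\end{equation}
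where $|r|+k|\nabla r|\les\Lambda k^{-d/2}+\Lambda^2k^{-d}$.
\end{lemma}

\begin{proof}
The bound on $|E|$ is Chebyshev's inequality. If $x'\notin E$ and $y\ge 2k$, the segment from $(x',0)$ to $(x',f(x'))$ stays at a distance $\gtrsim k+|x-x'|$ from $X$. Hence
$$
|r(X)|\les\int_{\R^d}\frac{|f(x')|\dd x'}{(k+|x-x'|)^{d+1}}+\int_E|\nabla G(x-x',y)|\dd x'
\les \|f\|_{L^2}k^{-1-d/2}+|E|k^{-d}.
$$
Each derivative of the kernel gains a factor $k^{-1}$.
\end{proof}

The region $\{2k\le y<f(x)\}$ has finite measure. By~\eqref{rearr} and~\eqref{split}, $u$ is integrable on it, uniformly in time. Removing a cutoff, we deduce that \eqref{weak} holds for every test function of the following kind.

\begin{definition}
A smooth function $\Phi(t,X)$ is $k$-admissible if it is bounded together with its first derivatives, and vanishes for $y\le 2k$.
\end{definition}

\subsection{The $L^2$ bound}
The next estimate is well known for smooth solutions \cite{CCGS}. We need it for graph solutions.

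\begin{lemma}\label{L:L2}
Every graph solution satisfies $\|f(t)\|_{L^2}\le\|f_0\|_{L^2}$.
\end{lemma}

\begin{proof}
For $y>0$, set $E_y=\{f>y\}$. For almost every $y>0$ and $x\in E_y$, it follows from \eqref{kernel}, \eqref{defq} and \eqref{defu} that
\begin{align*}
u\cdot e&=-\frac12+\frac12\int_{\R^d}\sgn(f(x')-y)P_{|f(x')-y|}(x-x')\dd x'\\
&\le-\frac12+\frac12\int_{E_y}P_{f(x')-y}(x-x')\dd x'.
\end{align*}
Integrating in $x$ gives $\int_{E_y}u\cdot e\dd x\le0$. Therefore, if $b=b(y)$ is nondecreasing and $k$-admissible for some $k>0$, then $\int\rho\,b\dd X$ is nonincreasing in time. Letting $b$ increase to $\max(y,0)$, we bound the $L^2$ norm of the positive part of $f$. The negative part is bounded by symmetry.
\end{proof}

\section{Nonlinearity}\label{S:3}

\subsection{A duality formula}
Since $\rho^2=\rho$, in the upper half-space we have $\rho u=-\rho e-\rho\nabla q$. The same form of the flux appears in Otto's relaxation of~\eqref{IPM} (see \cite{Otto,CFG}). It has the following consequence.

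\begin{proposition}[Duality formula]\label{P:dual}
Let $f$ be a graph solution, let $\Phi$ be $k$-admissible, and let $E$ and $r$ be given at each time by Lemma~\ref{L:split}. Then
\begin{equation}\label{dual}
\ddt\int\rho\,\Phi\dd X=\int\rho\,(\partial_t\Phi-\partial_y\Phi)\dd X+\int_E\Psi(x',f(x'))\dd x'-\int\rho\; r\cdot\nabla\Phi\dd X,
\end{equation}
where
\begin{equation}\label{Psi}
\Psi(X')=\int\rho(X)\,\nabla\Phi(X)\cdot\nabla G(X'-X)\dd X.
\end{equation}
\end{proposition}

\begin{proof}
Insert~\eqref{split} in~\eqref{weak}, apply Fubini's theorem (which is justified by~\eqref{rearr}), and use that $\nabla G$ is odd.
\end{proof}

\subsection{Horizontal sections in 3D}
In this paragraph $d=2$. Fix $c>0$ and $M>0$. Let $L\ge1$ and $\eps\le c/4$, and let $f$ be a graph solution on $[0,\eps L]$ with $\|f_0\|_{L^2}\le ML$. We measure heights in units of $L$, in a frame which falls with unit speed:
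\begin{equation}\label{defh}
h(\tau,x)=\frac{f(L\tau,x)}{L}+\tau-c,\qquad 0\le\tau\le\eps.
\end{equation}
For a bounded measurable set $D\subset\R^2$, define
$$
T_D\varphi(x')=\int_D\nabla\varphi(x)\cdot N(x'-x)\dd x,\qquad N(\xi)=\frac{\xi}{2\pi|\xi|^2}\cdot
$$
If $\nabla\varphi$ is bounded, then $T_D\varphi$ is bounded and continuous. For $0<b\le c/4$, we measure the difference between $D$ and the sections $\{h>z\}$, $|z|\le b$, by the set
$$
B=B(D,b,\tau)=\{x\notin D: h(\tau,x)>-b\}\cup\{x\in D: h(\tau,x)\le b\}.
$$

\begin{proposition}\label{P:sections}
Let $\varphi\in C^\infty(\R^2)\cap W^{1,\infty}(\R^2)$. Let $w\in C^\infty(\R)$ be supported in $[-b,b]$, and set $W(z)=\int_{-\infty}^zw$. Then $|B|\les1$ and
\begin{equation}\label{sections}
\begin{aligned}
&\Big|\ddtau\int\varphi\,W(h)\dd x-\int w(h)\,T_D\varphi\dd x\Big|\\
&\qquad\les\|\nabla\varphi\|_{L^\infty}|B|^{1/2}\Big(\int|w(h)|\dd x+\|w\|_{L^1}\Big)\\
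&\qquad\quad+\|\nabla\varphi\|_{L^1(D)}\|w\|_{L^1}+\frac1L\|\varphi\|_{W^{1,\infty}}\|w'\|_{L^\infty}.
\end{aligned}
\end{equation}
The implicit constants depend only on $c$, $M$ and $|D|$.
\end{proposition}

\begin{proof}
Take $k=cL/4$. By Lemmas~\ref{L:split} and~\ref{L:L2}, we have $|E|\les1$ and $|r|\les1/L$. Since $\{h>-b\}\subset E$, it follows that $|B|\le|E|+|D|\les1$.

Set $z=(y+t)/L-c$ and $\Phi=\varphi(x)w(z)$. For $t\le \eps L$ this function is $k$-admissible, and $\partial_t\Phi=\partial_y\Phi$. In the variables $(x,z)$ we have
$$
\rho=\one_{\{z<h(x)\}},\qquad \dd X=L\dd x\dd z,\qquad \nabla\Phi=\big(w\nabla\varphi,\;L^{-1}\varphi\, w'\big).
$$
The left-hand side of~\eqref{dual} is therefore $\ddtau\int\varphi\,W(h)\dd x$. We estimate the terms on the right.

\emph{Step 1: the low part.} Since $\{h>-b\}\subset D\cup B$, we have
$$
\Big|\int\rho\;r\cdot\nabla\Phi\dd X\Big|\les\|w\|_{L^1}\int_{D\cup B}|\nabla\varphi|\dd x+\frac1L\|\varphi\|_{L^\infty}\|w'\|_{L^\infty}.
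$$
This is acceptable because $|B|\les|B|^{1/2}$.

\emph{Step 2: the vertical derivative.} Write $\Psi(x',f(x'))=\Psi_1(x')+\Psi_2(x')$, where $\Psi_1$ and $\Psi_2$ come from the horizontal and vertical components of $\nabla\Phi$. By~\eqref{kernel},
$$
\int_E|\partial_yG(x'-x,Lz)|\dd x\les\min\{1,(Lz)^{-2}\}.
$$
Integrating in $z$, we get $|\Psi_2|\les L^{-1}\|\varphi\|_{L^\infty}\|w'\|_{L^\infty}$, which we integrate over $E$.

\emph{Step 3: the horizontal derivatives.} A direct computation gives
$$
L\,\nabla_xG(\xi,Lz)=N(\xi)\,\kappa_{|\xi|/L}(z),\qquad \kappa_a(z)=\frac{a^2}{2(a^2+z^2)^{3/2}}\cdot
$$
Consequently,
$$
\Psi_1(x')=\int\nabla\varphi(x)\cdot N(x'-x)\,\Big[\kappa_{|x-x'|/L}*\big(w\,\one_{(-\infty,h(x))}\big)\Big](h(x'))\dd x .
$$
The function $w\one_{(-\infty,h(x))}-\one_D(x)w$ vanishes if $x\notin B$, and it is bounded by $|w|$ in any case. Moreover $\int\kappa_a=1$ and $\int|z|\kappa_a=a$, so that
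$$
|N(\xi)|\,\big|\kappa_{|\xi|/L}*v-v\big|\le\frac{\|w'\|_{L^\infty}}{2\pi L}\qquad\text{for } v=w\text{ and for } v=|w|.
$$
Using~\eqref{rearr}, we conclude that
$$
\big|\Psi_1(x')-w(h(x'))T_D\varphi(x')\big|\les\|\nabla\varphi\|_{L^\infty}\Big(|B|^{1/2}|w(h(x'))|+\frac{\|w'\|_{L^\infty}}{L}\Big).
$$
It remains to integrate over $E$, and to note that $w(h)=0$ outside $E$.
\end{proof}

\subsection{A test function which detects a distant sink}
The next lemma is a variant of Runge's theorem, with the classical proof by duality.

\begin{lemma}\label{L:Runge}
Let $K_1,K_2\subset\R^2$ be compact. Assume that $K_2$ has nonempty interior and lies in the unbounded component of $\R^2\setminus K_1$. Let $V$ be an open neighbourhood of $K_2$ which does not meet $K_1$. Then, for any $\eta>0$, there exists $\varphi\in C_c^\infty(V)$ such that $|T_{K_2}\varphi-1|<\eta$ on $K_1$.
\end{lemma}

\begin{proof}
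Let $\nu$ be a finite signed measure on $K_1$ which annihilates $T_{K_2}\varphi$ for all $\varphi\in C_c^\infty(V)$. By the Hahn--Banach theorem, it is enough to show that $\nu(K_1)=0$. The potential $\pi_\nu=\frac1{2\pi}\log|\cdot|*\nu$ is harmonic outside $K_1$, and
$$
0=\int T_{K_2}\varphi\dd\nu=-\int_{K_2}\nabla\varphi\cdot\nabla \pi_\nu\dd x .
$$
Choosing $\varphi=\pi_\nu$ near $K_2$ shows that $\nabla\pi_\nu=0$ in the interior of $K_2$. Hence $\pi_\nu$ is constant in the unbounded component of $\R^2\setminus K_1$. Since $2\pi\,\pi_\nu(x)=\nu(K_1)\log|x|+o(1)$ at infinity, we get $\nu(K_1)=0$.
\end{proof}

\section{Nonlinear estimates}\label{S:4}

In this section we prove Theorem~\ref{T:3D}. By symmetry we may assume that $g$ satisfies~(S). We suppose that $L$ and $f_0$ satisfy the assumptions of the theorem and that a graph solution exists on $[0,\eps L]$, and we reach a contradiction for small $\eps$. We use the function $h$ of~\eqref{defh}, which satisfies
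\begin{equation}\label{h0}
\|h(0)-(g-c)\|_{L^\infty}\le\eps^2 .
\end{equation}
The implicit constants depend only on $g$ and $M$. The symbol $o(1)$ refers to $\eps\to0$, uniformly in all other parameters.

\subsection{The test functions}
The compact set $\{g=c\}$ is a finite union of $C^1$ curves, with one transversal crossing. Hence $K$ has finitely many components, each with nonempty interior, and
\begin{equation}\label{tube}
\big|\{x:\operatorname{dist}(x,\partial K)\le\lambda\}\big|\les\lambda\qquad\text{for } 0<\lambda\le1 .
\end{equation}

Fix $\eta=1/42$. By Lemma~\ref{L:Runge}, there is $\varphi\in C_c^\infty(\R^2)$, with support disjoint from $K\setminus K_2$, such that $T_K\varphi=T_{K_2}\varphi$ satisfies $|T_K\varphi-1|<\eta$ on $K_1$. By continuity, we can then choose $\chi\in C_c^\infty(\R^2;[0,1])$, equal to $1$ near $K_1$, such that
\begin{equation}\label{chi}
\supp\chi\cap\big((K\setminus K_1)\cup\supp\varphi\big)=\emptyset,\qquad |T_K\varphi-1|\le\eta\ \text{ on }\supp\chi .
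\end{equation}
Observe that $\nabla\chi=0$ on $K$.

Fix also $\omega\in C^\infty(\R)$, positive on $(-1,1)$, zero elsewhere, and with integral $1$. Set $\omega_\ell(z)=\ell^{-1}\omega(z/\ell)$ and $\Omega_\ell(z)=\int_{-\infty}^z\omega_\ell$. Then
\begin{equation}\label{omega}
\one_{[-\ell,\ell]}\les\ell\,\omega_{2\ell},\qquad |\omega_\ell'|\les\ell^{-1}\omega_{2\ell},\qquad \|\omega_\ell''\|_{L^\infty}\les\ell^{-3}.
\end{equation}

\begin{lemma}\label{L:coarea}
There exists $a>0$ such that, as $\ell\to0$,
$$
\int\omega_\ell(g-c)\dd x\sim a\log\frac1\ell,\qquad \int(1-\chi)\,\omega_\ell(g-c)\dd x\les1 .
$$
\end{lemma}

\begin{proof}
Outside any neighbourhood of the saddle, $|\nabla g|$ is bounded from below near $\{g=c\}$. The integral of $\omega_\ell(g-c)$ over that region is thus bounded. Near the saddle, the Morse lemma provides $C^1$ coordinates in which $g-c=\xi_1\xi_2$. The image of the Lebesgue measure on $[-\lambda,\lambda]^2$ under $\xi\mapsto\xi_1\xi_2$ has the density $2\log(\lambda^2/|z|)$ on $|z|<\lambda^2$. The Jacobian of the change of coordinates is continuous and $\lambda$ is arbitrarily small. The result follows, with $a$ equal to twice the Jacobian at the saddle.
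\end{proof}

The strength of the sink at the scale $\ell$, and the part of it which is not carried by the column over $K_1$, are measured by
$$
m_\ell(\tau)=\int\omega_\ell(h)\dd x,\qquad n_\ell(\tau)=\int(1-\chi)\,\omega_\ell(h)\dd x .
$$
We only use scales $\eps^{11/10}\le\ell\le8\eps$. For these, \eqref{h0} and~\eqref{omega} give
$$
|\omega_\ell(h(0))-\omega_\ell(g-c)|\les\eps^2\ell^{-1}\omega_{4\ell}(g-c).
$$
Therefore, by Lemma~\ref{L:coarea},
\begin{equation}\label{mn0}
m_\ell(0)=(a+o(1))\log\frac1\ell,\qquad n_\ell(0)\les1 .
\end{equation}
Since $L\ge\eps^{-5/2}$, we also have
\begin{equation}\label{small}
\eps\,\ell^{-3}L^{-1}\le\eps^{1/5},\qquad \ell^{-2}L^{-1}\le\eps^{3/10}.
\end{equation}

\subsection{The sink falls with unit speed}

\begin{lemma}\label{L:m}
For $\eps^{11/10}\le\ell\le8\eps$ and $\tau\le\eps$, we have $m_\ell(\tau)=m_\ell(0)+o(1)$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{P:sections} with the constant function $1$ and $w=\omega_\ell'$, so that $W=\omega_\ell$. This gives $|m_\ell'|\les\ell^{-3}L^{-1}$, and we conclude by~\eqref{small}.
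\end{proof}

\subsection{The sections barely move}

\begin{lemma}\label{L:B}
For $\tau\le\eps$, we have $|B(K,2\eps,\tau)|\les\eps^{1/2}\log(1/\eps)$.
\end{lemma}

\begin{proof}
Choose smooth functions $\zeta_\pm$ with values in $[0,1]$ and $|\nabla\zeta_\pm|\les\eps^{-1/2}$ as follows. The function $\zeta_+$ vanishes on $K$ and equals $1$ at distance at least $\eps^{1/2}$ from $K$. The function $\zeta_-$ vanishes outside $K$ and equals $1$ at distance at least $\eps^{1/2}$ from $\R^2\setminus K$. Set $W_\pm(z)=\Omega_\eps(z\pm3\eps)$ and
$$
Q(\tau)=\int\zeta_+W_+(h)\dd x+\int\zeta_-\big(1-W_-(h)\big)\dd x .
$$
We have $W_+=1$ on $[-2\eps,+\infty)$ and $W_-=0$ on $(-\infty,2\eps]$. Hence~\eqref{tube} implies
$$
|B(K,2\eps,\tau)|\les Q(\tau)+\eps^{1/2}.
$$
By~\eqref{h0}, \eqref{omega} and Lemma~\ref{L:coarea},
$$
Q(0)\le\big|\{|g-c|\le5\eps\}\big|\les\eps\log(1/\eps).
$$
Finally, apply Proposition~\ref{P:sections} with $D=\emptyset$, $b=4\eps$, the functions $\zeta_\pm$ and $w=W_\pm'$. Since $0\le W_\pm'\les\omega_{8\eps}$, Lemma~\ref{L:m} gives
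$$
|Q'|\les\eps^{-1/2}\big(m_{8\eps}+1+\eps^{-2}L^{-1}\big)\les\eps^{-1/2}\log(1/\eps).
$$
Integrating over $[0,\eps]$ completes the proof.
\end{proof}

\subsection{The sink stays in its column}

\begin{lemma}\label{L:n}
For $\eps^{11/10}\le\ell\le2\eps$ and $\tau\le\eps$, we have $n_\ell(\tau)\les1$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{P:sections} with $D=K$, $b=2\eps$, the function $1-\chi$ and $w=\omega'_\ell$. Since $\nabla\chi=0$ on $K$, both $T_K(1-\chi)$ and $\|\nabla\chi\|_{L^1(K)}$ vanish. By~\eqref{omega},
$$
|n_\ell'|\les|B(K,2\eps,\tau)|^{1/2}\ell^{-1}(m_{2\ell}+1)+\ell^{-3}L^{-1}.
$$
Using Lemmas~\ref{L:m} and~\ref{L:B}, we obtain
$$
|n_\ell(\tau)-n_\ell(0)|\les\eps^{\frac14-\frac1{10}}\big(\log(1/\eps)\big)^{3/2}+\eps^{1/5},
$$
and we conclude by~\eqref{mn0}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{T:3D}}
The position of the column over $K_2$, averaged over the heights $|z|\le\ell$, is measured by
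$$
I_\ell(\tau)=\int\varphi\,\Omega_\ell(h)\dd x,\qquad \eps^{11/10}\le\ell\le\eps.
$$
Apply Proposition~\ref{P:sections} with $D=K$, $b=2\eps$ and $w=\omega_\ell$. By Lemmas~\ref{L:m} and~\ref{L:B} and by~\eqref{small}, the right-hand side of~\eqref{sections} is $O(1)$. Thus
$$
I_\ell'=m_\ell+\int\chi\,(T_K\varphi-1)\,\omega_\ell(h)\dd x+\int(1-\chi)(T_K\varphi-1)\,\omega_\ell(h)\dd x+O(1).
$$
By~\eqref{chi}, the first integral is at most $\eta\,m_\ell$ in absolute value. The second one is $O(n_\ell)$, which is $O(1)$ by Lemma~\ref{L:n}. Hence
$$
|I_\ell'-m_\ell|\le\eta\,m_\ell+O(1).
$$
We now compare the scale $\ell=\eps^{11/10}$ with the scale $\eps$. Since $\frac{11}{10}(1-\eta)-(1+\eta)=\frac1{20}$, it follows from~\eqref{mn0} and Lemma~\ref{L:m} that
\begin{equation}\label{lower}
(I_\ell-I_\eps)'\ge\Big(\frac{a}{20}+o(1)\Big)\log\frac1\eps\qquad\text{on }[0,\eps].
\end{equation}
On the other hand, $|\Omega_\ell-\Omega_\eps|\le\one_{[-\eps,\eps]}$, and $\chi=0$ on $\supp\varphi$. Therefore, by~\eqref{omega} and Lemma~\ref{L:n},
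\begin{equation}\label{upper}
|I_\ell-I_\eps|\les\eps\, n_{2\eps}\les\eps\qquad\text{on }[0,\eps].
\end{equation}
Integrating~\eqref{lower} over $[0,\eps]$ and comparing with~\eqref{upper}, we find $\log(1/\eps)\les1$. This is false for $\eps\le\eps_0(g,M)$. Hence $T^*(f_0)\le\eps L$. The last assertion of the theorem follows by taking $\eps=L^{-2/5}$. \qed

\section{Breakdown results}\label{S:5}

It remains to prove Theorems~\ref{T:2D} and~\ref{main}. In 2D the sink created by a critical point is much stronger, and a single scale is enough.

\subsection{Setting of the 2D problem}
Let $d=1$ and let $g$ satisfy~(C). The set $\{g=c\}$ is compact and discrete, hence finite. By symmetry we may assume that $c>0$ and that $x_2$ is its largest point. Then $x_1<x_2$ and $g'(x_2)<0$. We set
$$
K=\{g\ge c\},\qquad \beta=\tfrac12g''(x_1),\qquad \delta=L^{-1/2}.
$$
Fix $A>0$, and suppose that, along a sequence $L\to+\infty$, there are graph solutions on $[0,A\delta]$ with initial data $Lg$. We have to bound $A$. Until further notice the implicit constants may depend on $g$, on $A$ and on the test functions. All limits are taken along the sequence and are uniform in $t\in[0,A\delta]$.

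We use the vertical coordinate $z=y-Lc$, and we now write $X=(x,z)$ and $h=f-Lc$. Take $k=cL/4$. By Lemmas~\ref{L:split} and~\ref{L:L2},
\begin{equation}\label{r2D}
|E|\les1,\qquad |r|\les\delta,\qquad |\nabla r|\les\delta^3 .
\end{equation}
Define a positive measure $\mu=\mu(t)$ on $\R^2$ by
$$
\langle\mu,\Theta\rangle=\int_E\Theta(x,h(x))\dd x .
$$
Let $\Theta$ be smooth with bounded derivatives, and supported in $|z|\le cL/2$. Then $\langle\mu,\Theta\rangle=\int\rho\,\partial_z\Theta\dd X$. Proposition~\ref{P:dual}, applied with $\Phi=\partial_z\Theta$, gives
\begin{equation}\label{mu}
\ddt\langle\mu,\Theta\rangle=-\langle\mu,\partial_z\Theta\rangle+\langle\mu,\Psi\rangle-\int\rho\;r\cdot\nabla\partial_z\Theta\dd X,
\end{equation}
where $\Psi$ is defined by~\eqref{Psi}.

\subsection{The limit configuration}
Let $\nu$ be the measure on the line $x=x_1$ given by
$$
\langle\nu,\Theta\rangle=\int_\R\Theta(x_1,\beta\xi^2)\dd\xi .
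$$

\begin{lemma}\label{L:limit}
\begin{enumerate}[i)]
\item $\rho\to\one_K(x)$ in $L^p_{\rm loc}(\R^2)$ for all $p<+\infty$.
\item $\langle\mu,\langle z\rangle^{-3/4}\rangle\les\delta$.
\item $\delta^{-1}\langle\mu,\Theta\rangle\to\langle\nu,\Theta\rangle$ for every continuous $\Theta$ such that $\langle z\rangle^{3/4}\Theta(X)\to0$ as $|X|\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
$i)$ At time $0$, $\rho=\one_{\{z<L(g(x)-c)\}}$ converges to $\one_K(x)$ almost everywhere. For $\Phi\in C_c^\infty(\R^2)$, the right-hand side of~\eqref{dual} is $O(1)$, by~\eqref{rearr} and~\eqref{r2D}. Since $t\le A\delta$, we deduce that $\rho(t)\to\one_K$ weakly-$*$. The convergence is strong because $0\le\rho\le1$ and the limit is an indicator function.

$ii)$ Let $\zeta\in C^\infty(\R;[0,1])$ equal $1$ on $[-\frac14,\frac14]$ and vanish outside $[-\frac12,\frac12]$. Set $v(z)=\langle z\rangle^{-3/4}\zeta(z/(cL))$. The norms $\|v'\|_{L^\infty}$ and $\|v''\|_{L^1}$ are bounded uniformly in $L$. Take $\Theta=v$ in~\eqref{mu}. By~\eqref{kernel}, we have $|\Psi|\le\frac12\|v''\|_{L^1}$. Together with~\eqref{r2D}, this shows that the right-hand side of~\eqref{mu} is $O(1)$, so that
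$$
\langle\mu(t),v\rangle\le\langle\mu(0),v\rangle+O(\delta).
$$
By (C), we have $|\{|g-c|\le\lambda\}|\les\lambda^{1/2}$ for $\lambda\le c/2$. A dyadic decomposition then gives
$$
\langle\mu(0),v\rangle\les\sum_{j\ge0}2^{-3j/4}(2^j/L)^{1/2}\les\delta .
$$
Finally, the region $|z|\ge cL/4$ contributes $O(|E|L^{-3/4})$ to $\langle\mu,\langle z\rangle^{-3/4}\rangle$.

$iii)$ By $ii)$, and since $\langle\nu,\langle z\rangle^{-3/4}\rangle<+\infty$, it is enough to consider $\Theta\in C_c^\infty(\R^2)$. Then $|\Psi(X')|\les\langle X'\rangle^{-1}$. By $ii)$ and~\eqref{r2D}, the right-hand side of~\eqref{mu} is now $O(\delta)$. Hence
$$
\delta^{-1}\langle\mu(t),\Theta\rangle=\delta^{-1}\int\Theta\big(x,L(g(x)-c)\big)\dd x+O(\delta).
$$
The regular points of $\{g=c\}$ contribute $O(1/L)$ to the last integral. Near $x_1$, we substitute $x=x_1+\delta\xi$ and conclude by dominated convergence.
\end{proof}

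\subsection{End of the proof of Theorem~\ref{T:2D}}
Let $\varphi\in C_c^\infty(\R)$ be nonnegative, equal to $1$ near $x_2$, and supported in an interval which contains no other point of $\{g=c\}$. Let $\omega\in C_c^\infty(\R)$ be any nonnegative function. Set
$$
\Theta(x,z)=\varphi(x)\omega(z),\qquad J(t)=\langle\mu(t),\Theta\rangle\ge0 .
$$
A change of variables shows that
\begin{equation}\label{J0}
L\,J(0)\to\frac{1}{|g'(x_2)|}\int\omega\dd z .
\end{equation}

We compute the limit of $\delta^{-1}J'$ from~\eqref{mu}. Since $\varphi(x_1)=0$, Lemma~\ref{L:limit} gives $\langle\mu,\partial_z\Theta\rangle=o(\delta)$. Next, by~\eqref{r2D} and Lemma~\ref{L:limit},
$$
\int\rho\;r\cdot\nabla\partial_z\Theta\dd X=r(x_2,0)\cdot\langle\mu,\nabla\Theta\rangle+O(\delta^3)=O(\delta^2).
$$
On the support of $\varphi$, the set $K$ coincides with $\{x\le x_2\}$. So we introduce
$$
\Psi_*(X')=\int_{\{x<x_2\}}\nabla\partial_z\Theta(X)\cdot\nabla G(X'-X)\dd X .
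$$
This function is continuous and $O(\langle X'\rangle^{-1})$. Statement $i)$ of Lemma~\ref{L:limit} with $p=3$, together with H\"older's inequality, shows that $\sup\langle X'\rangle|\Psi(X')-\Psi_*(X')|\to0$. Statements $ii)$ and $iii)$ then imply
$$
\delta^{-1}J'\to\langle\nu,\Psi_*\rangle .
$$

Set $\lambda=x_2-x_1>0$. If $X'=(x_1,z')$, the field $X\mapsto\nabla G(X'-X)$ is divergence free on the support of $\Theta$. Integrating by parts, we get
$$
\Psi_*(x_1,z')=\int\omega'(z)\,\partial_xG(-\lambda,z'-z)\dd z=-\frac12\int\omega'(z)P_\lambda(z'-z)\dd z .
$$
Consequently,
\begin{equation}\label{J1}
\delta^{-1}J'\to\frac12\int\omega\,U'\dd z,\qquad\text{where}\quad U(z)=\int_\R P_\lambda(z-\beta\xi^2)\dd\xi .
\end{equation}
Combining \eqref{J0} and~\eqref{J1} with $J(A\delta)\ge0$ and $L\delta^2=1$, we obtain
$$
\int\omega\,\Big(\frac1{|g'(x_2)|}+\frac A2\,U'\Big)\dd z\ge0 .
$$
Since $\omega\ge0$ is arbitrary, this means that
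$$
A\,|g'(x_2)|\,\sup(-U')\le2 .
$$
By scaling, $U(z)=(\lambda|\beta|)^{-1/2}U_\pm(z/\lambda)$, where $\pm$ is the sign of $\beta$ and $U_\pm=P_1*(\pm z)_+^{-1/2}$. These two functions are smooth and positive, and they tend to $0$ at infinity. Hence $\sup(-U_\pm')$ is a positive absolute constant, and
$$
A\le C_*\,\frac{|g''(x_1)|^{1/2}\lambda^{3/2}}{|g'(x_2)|}\cdot
$$
This is the announced bound.

Finally, let $g$ be a Morse function with at least three critical points and with distinct nonzero critical values. One of the critical points is not a global extremum; let $c$ be its value. Since $c\ne0$ and $g$ tends to $0$ at infinity, $g-c$ takes both signs. It therefore changes sign at some point, which cannot be a nondegenerate critical point. Thus (C) holds. \qed

\subsection{Proof of Theorem~\ref{main}}
Let $\mathcal G$ be the interior in $H^s(\R^d)$ of the set of profiles $g$ such that $T^*(Lg)<+\infty$ for all large $L$.

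\emph{Step 1.} We claim that $\mathcal G$ contains every $g\in C_c^\infty$ which satisfies (S) if $d=2$, or (C) if $d=1$.

If $d=2$, apply Theorem~\ref{T:3D} with $M=\|g\|_{L^2}+1$ and $\eps=\eps_0$. It gives $T^*(L\tilde g)\le\eps_0L$ whenever $L\ge\eps_0^{-5/2}$, $\|\tilde g-g\|_{L^\infty}\le\eps_0^2$ and $\|\tilde g-g\|_{L^2}\le1$. Since $s>1$, these $\tilde g$ include a neighbourhood of $g$ in $H^s$.

If $d=1$, then $H^s$ embeds in $C^2$, and condition (C) is open. Indeed, let $\tilde g$ be close to $g$ in $C^2$. It has a unique critical point near $x_1$, which is nondegenerate, with a value $\tilde c$ close to $c$. Away from $x_1$, $|g'|$ is bounded from below where $g$ is close to $c$. So $\tilde g$ has no other critical point on the level $\tilde c$, and the regular crossings persist. Theorem~\ref{T:2D} then applies to $\tilde g$.

\emph{Step 2.} Such functions are dense. Fix $g_*\in C_c^\infty$ which satisfies the relevant condition with $c=1$. For $d=2$, take a function whose only critical point on the level $1$ is a nondegenerate saddle, and add far away a radial bump of height $2$ for which $1$ is a regular value. For $d=1$, take two bumps with disjoint supports, with nondegenerate maxima of heights $1$ and $2$, and with no other critical point at a positive height.

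Given $g\in C_c^\infty$, choose $x_0$ so that $g$ and $g_*(\cdot-x_0)$ have disjoint supports. By Sard's theorem, $g$ has regular values $c>0$ which are arbitrarily small. For these, $g+c\,g_*(\cdot-x_0)$ satisfies the relevant condition at the level $c$, and it tends to $g$ in $H^s$ as $c\to0$. Since $C_c^\infty$ is dense in $H^s$, the set $\mathcal G$ is dense. \qed

\end{document}
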